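\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Lb}{\overline{\Lambda}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mL}{\mathsf{L}}
\newcommand{\mE}{\mathsf{E}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\numberwithin{equation}{subsection}
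\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title[Selmer near-companions]{Selmer near-companions and the $2$-power torsion of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_1$ and $E_2$ be elliptic curves over a number field. Mazur and Rubin conjectured that if the $n$-Selmer groups of their quadratic twists agree up to bounded error, then $E_1[n]\cong E_2[n]$. Yu proved this for $n=2$. We prove it for every power of $2$, in a sharp form: for such $n$ the Selmer groups agree up to bounded error if and only if $E_1[2n]\cong E_2[2n]$. The proof shows how to prescribe, up to bounded error, the $2^k$-Selmer group of a quadratic twist of any abelian variety.
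\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $E$ be an elliptic curve over a number field $K$, and write $E^\chi$ for its twist by a quadratic character $\chi$ of $G_K$. In \cite{MR}, Mazur and Rubin asked how much of $E$ can be recovered from the Selmer groups $\Sel_n(E^\chi/K)$. Two curves $E_1,E_2$ are \textbf{$n$-Selmer companions} if $\Sel_n(E_1^\chi/K)\cong\Sel_n(E_2^\chi/K)$ for all $\chi$. They are \textbf{$n$-Selmer near-companions} if these two groups map to a common abelian group with kernels and cokernels of order bounded independently of $\chi$.

A suitable isomorphism between torsion subgroups makes two curves near-companions \cite[Theorem 7.13]{MR}. Mazur and Rubin proposed the following converse \cite[Conjecture 7.15]{MR}.

\begin{conj}[Mazur--Rubin]\label{conj}
If $E_1$ and $E_2$ are $n$-Selmer near-companions over $K$, then $E_1[n]\cong E_2[n]$ as $G_K$-modules.
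\end{conj}

Yu \cite{Yu} proved the case $n=2$, and to our knowledge no other case was known. There are variants for twists of prime order \cite{Kim} and for modular forms \cite{AJS}. Even for $n=2$ a gap remained, since the sufficient condition of Mazur and Rubin is $E_1[4]\cong E_2[4]$, while Yu's necessary condition is $E_1[2]\cong E_2[2]$.

For $n=2^k$, one has to separate curves whose torsion agrees to a high level. This requires twists with many Selmer classes of large order, together with control of both curves at once. Smith \cite{Smith} determines the distribution of $2^\infty$-Selmer groups in twist families under hypotheses on the Galois module. Without such hypotheses, Kim and Yu \cite{KY} recently controlled the Cassels--Tate pairing on $2$-Selmer groups. They showed that every elliptic curve, and certain abelian varieties, have twists of bounded rank whose Tate--Shafarevich groups have arbitrarily large direct summands $(\Z/2)^r$.

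\subsection{A matrix model for the Selmer group}\label{model}
We now introduce the objects needed to state our results and outline the method. Fix $k\ge1$ and a principally polarized abelian variety $A/K$. Put
$$M=A[2^k]=T_2A/2^kT_2A,\qquad F=K(A[2]),\qquad \Gamma=\Gal(F/K).$$
For $g\in G_F$, the operator $\xi(g)=(g-1)/2$ preserves $T_2A$ and so acts on $M$. Let $\Lambda\subset\End(M)$ be the subring generated by the image of $G_K$ and by the $\xi(g)$.

The Weil pairing $\langle\,,\rangle$ defines an adjoint $*$ on $\End(M)$. If $\omega$ is the $2$-adic cyclotomic character, then
\begin{equation}\label{adjoint}
g^*=\omega(g)g^{-1},\qquad \xi(g)^*=\tfrac{\omega(g)-1}{2}\,g^{-1}-g^{-1}\xi(g),
\end{equation}
so $\Lambda$ is stable under $*$. For a matrix $H$ over $\Lambda$ we write $H^*$ for the transpose with $*$ applied to each entry. We call $H$ \textbf{Hermitian} if $H^*=H$.

\begin{defn}
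Two finite abelian groups are \textbf{$C$-close} if they are joined by a chain of homomorphisms, in either direction, such that the product of the orders of all kernels and cokernels is at most $C$.
\end{defn}

If $G$ and $G'$ are $C$-close, then the orders of $2^iG$ and $2^iG'$ differ by a factor of at most $C$, for every $i\geq 0$.

We construct twists $\chi_x$ indexed by the points $x$ of a large cube $\{0,1\}^V$. Up to bounded error, the Selmer group of $A^{\chi_x}$ is the kernel of a matrix $f(x)$ over $\Lambda$. Modulo $2^{j+1}$, this matrix is a polynomial in $x$ of degree at most $3j$. We cannot compute the polynomial, but its terms of degree $3j$ are built from Legendre and R\'edei symbols alone, and we can arrange these with the Chebotarev theorem. This forces $f(x)$ to be equidistributed in enough directions to reach any target, up to bounded error.

Several ingredients come from earlier work. The use of grids of twists, and of alternating sums over cubes in them, is due to Smith \cite{Smith}, although we need neither his theorems nor his higher governing fields. Our matrix is an arithmetic Alexander matrix, obtained from Koch's presentation of a Galois group with restricted ramification \cite{Koch,Morishita}. Lemma \ref{redei} rests on R\'edei reciprocity (see \cite{Stev}), and Lemma \ref{spin} is a pigeonhole argument in the spirit of \cite{KLR}. Repeated Cauchy--Schwarz over blocks of auxiliary primes is also used, for cubic twists, in the appendix to \cite{cubic}.

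\subsection{Statement of the results}
Our main theorem classifies the near-companions for every power of $2$.

\begin{thm}\label{main}
Let $E_1,E_2$ be elliptic curves over a number field $K$, and let $k\ge1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $E_1$ and $E_2$ are $2^k$-Selmer near-companions over $K$.
\item[(ii)] The ratio $\#\Sel_{2^k}(E_1^\chi/K)/\#\Sel_{2^k}(E_2^\chi/K)$ and its inverse are bounded as $\chi$ varies.
\item[(iii)] $E_1[2^{k+1}]\cong E_2[2^{k+1}]$ as $G_K$-modules.
\end{enumerate}
In particular, Conjecture \ref{conj} holds whenever $n$ is a power of $2$.
\end{thm}

Thus the congruence modulo $2^{k+1}$ in the criterion for $2^k$-Selmer companions \cite[Theorem 3.1]{MR} is necessary. We deduce Theorem \ref{main} from the following existence theorem.

\begin{thm}\label{prescribe}
Let $A$, $K$, $k$ and $\Lambda$ be as in \S\ref{model}. There is a constant $C=C(A,K,k)$ with the following property. Let $H$ be a Hermitian matrix over $\Lambda$ with zero diagonal, of any size $n$. Then there are infinitely many quadratic characters $\chi$ such that, for every direct factor $B$ of $A$, the group $\Sel_{2^k}(B^\chi/K)$ is $C$-close to the kernel of $H$ on $B[2^k]^n$.
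\end{thm}

The point is that $C$ does not depend on $H$ or on $n$. We record two more consequences. The second extends the growth theorem of \cite{KY} to all abelian varieties and all powers of $2$.

\begin{cor}\label{isog}
Two elliptic curves over $K$ are $2^k$-Selmer near-companions for all $k$ if and only if there is a $K$-isogeny of odd degree between them.
\end{cor}

\begin{cor}\label{sha}
Let $B\ne0$ be an abelian variety over $K$ and let $k\geq1$. For every $r$, there are infinitely many $\chi$ such that $\Sha(B^\chi/K)$ has a direct summand $(\Z/2^k)^r$, while the rank of $B^\chi(K)$ is bounded independently of $r$.
\end{cor}

In \S\ref{symbols} we collect what we need about Legendre and R\'edei symbols. In \S\ref{modtwo} we solve the problem modulo $2$. We build the family of twists in \S\ref{family} and prove Theorem \ref{prescribe} in \S\ref{equi}. The remaining results are deduced in \S\ref{apps}.

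\subsection{Odd moduli}
For general $n$, Theorem \ref{main} gives the $2$-primary part of Conjecture \ref{conj}. We prove nothing about the odd part. For an odd prime $\ell$, the conjecture for even one pair with $E_1[\ell]\not\cong E_2[\ell]$ would give a family of quadratic twists with unbounded $\ell$-Selmer rank. Mazur and Rubin note in \cite{MR} that no such family is known.

\subsection{Notation}
In \S\S\ref{symbols}--\ref{equi}, \textbf{bounded} means bounded in terms of $A$, $K$ and $k$ only, and \textbf{close} means $C$-close with $C$ bounded. Cochains are continuous.

Put $\Lb=\Lambda/2\Lambda$ and $R=\F_2[\Gamma]$. We give $R$ the involution $\gamma^*=\gamma^{-1}$ and write $\varepsilon:R\to\F_2$ for the augmentation. Since $g=1+2\xi(g)$ for $g\in G_F$, there is a ring homomorphism $R\to\Lb$ compatible with $*$, which we often leave implicit. The group $G_K$ acts on $R$ by left multiplication, and Shapiro's lemma gives
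$$H^1(K,R)=F^\times/F^{\times2},\qquad H^2(K,R)=\Br(F)[2].$$
We use the Chebotarev theorem and class field theory freely.

\section{Legendre and R\'edei Symbols}\label{symbols}

\subsection{Marked primes}
Fix a finite set $S$ of places of $K$ containing the archimedean places, the places above $2$ and the places of bad reduction, and such that $\mathcal O_{F,S}$ is a principal ideal domain. Let $F_0$ be the maximal abelian extension of $F$ of exponent $2$ unramified outside $S$, and put $F_1=F_0(A[2^{k+1}])$.

By class field theory, $\Gal(F_0/F)$ is the quotient of $\prod_{v\mid S}F_v^\times/F_v^{\times2}$ by $\mathcal O_{F,S}^\times$, and the Frobenius of a prime $(\pi)$ is the class of $\pi$. Fix a set of representatives for this quotient that contains $1$. Fix also a primitive $2^k$-th root of unity $\zeta$.

\begin{defn}
A \textbf{marked prime} is a prime $p\notin S$ of $K$ that splits completely in $F$, together with the following choices:
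\begin{itemize}
\item a place of $\overline K$ above $p$, with decomposition group $D_p\subset G_F$;
\item elements $\sigma_p,\phi_p\in D_p$ lifting a generator of tame inertia and the Frobenius;
\item a generator $\pi_p$ of the prime of $\mathcal O_{F,S}$ below the chosen place, whose square class at $S$ is one of our representatives.
\end{itemize}
It is \textbf{standard} if $\phi_p\in G_{F_1}$. In that case we require that $\sigma_p$ multiply the $2^k$-th roots of a uniformizer by $\zeta$.
\end{defn}

Marked primes used together always lie over distinct primes of $K$. If $p$ is standard, then $\mu_{2^{k+1}}\subset K_p$ and $\xi(\phi_p)=0$ in $\Lambda$.

Write $[y]:G_F\to\F_2$ for the Kummer character of $y\in F^\times$. For a marked prime $p$, choose a cocycle $c_p:G_K\to R$ with
$$c_p(g)=\sum_{\gamma\in\Gamma}[\gamma\pi_p](g)\,\gamma\qquad(g\in G_F).$$
It is unramified outside $S\cup\{p\}$, and $c_p(\sigma_q)=\delta_{pq}$. We put
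$$\psi_p=\varepsilon\circ c_p\in\Hom(G_K,\F_2),\qquad L_{pq}=c_q(\phi_p)\in R.$$
For $p\neq q$, the element $L_{pq}$ records the Legendre symbols between the primes of $F$ above $p$ and $q$.

For a finite set $Z$ of marked primes, put
$$L_Z=(L_{pq})_{p,q\in Z},\qquad X_Z=L_Z+\diag(\xi(\phi_p)).$$
These are matrices over $R$ and $\Lb$ respectively. A column vector $y\in R^Z$ is \textbf{balanced} if the class of $\sum_pc_py_p$ is locally trivial at $S$. The basis vector $e_p$ is balanced if $p$ is standard, and $e_p+e_q$ is balanced if $\phi_p$ and $\phi_q$ agree on $F_1$.

\begin{lem}\label{quadrec}
Put $\kappa_p=(Np-1)/2\in\F_2$. If $y,y'\in R^Z$ and $y$ is balanced, then
$$y^*\bigl(L_Z+L_Z^*+\diag(\kappa_p)\bigr)y'=0\qquad\text{and}\qquad y^*(X_Z+X_Z^*)y'=0.$$
In particular, if $p$ is standard then $L_{pq}=L_{qp}^*$ for all $q$, including $q=p$.
\end{lem}

\begin{proof}
For characters $a,b:D_p\to\F_2$, the invariant of $a\cup b$ is
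$$a(\sigma_p)b(\phi_p)+a(\phi_p)b(\sigma_p)+\kappa_pa(\sigma_p)b(\sigma_p).$$
Pair $r,r'\in R$ by taking the coefficient of $1$ in $r^*r'$. This pairing is $G_K$-invariant. The cup product of $\sum c_py_p$ and $\sum c_py'_p$ has trivial invariants outside $Z$. The sum of its invariants at $Z$ is the coefficient of $1$ in the first expression, which therefore vanishes. Replacing $y'$ by $y'\gamma$ gives the other coefficients. The second identity follows because $\xi(\phi_p)^*=\xi(\phi_p)+\kappa_p$ in $\Lb$, by \eqref{adjoint}.
\end{proof}

We cannot prescribe the diagonal entries $L_{pp}$, but we can make them constant.

\begin{lem}\label{spin}
There are an element $s=s^*\in R$, a finite Galois extension $F_2/K$ containing $F_1$, and an element $g_0\in G_{F_1}$ with the following property. For every $g\in g_0G_{F_2}$ and every finite Galois extension $\Omega/K$, there are infinitely many standard primes $p$ with $L_{pp}=s$ and $\phi_p|_\Omega=g|_\Omega$.
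\end{lem}

\begin{proof}
For $s\in R$, consider the set of $g\in G_{F_1}$ such that every neighborhood of $g$ contains $\phi_p$ for infinitely many standard $p$ with $L_{pp}=s$. These finitely many sets are closed, and they cover $G_{F_1}$ by Chebotarev. So one of them has nonempty interior. Lemma \ref{quadrec} gives $s=s^*$.
\end{proof}

From now on all marked primes are chosen unramified in $F_2$, so that the conjugates of each $\sigma_q$ lie in $G_{F_2}$. For any finite list of marked primes $q$, the map $g\mapsto(c_q(g))_q$ then sends $g_0G_{F_2}$ onto a full power of $R$. This proves the following.

\begin{cor}\label{choose}
Given finitely many marked primes $q$ and elements $\ell_q\in R$, there are infinitely many standard $p$ with $\phi_p\in g_0G_{F_2}$, with $L_{pp}=s$, and with $L_{pq}=\ell_q$ for all $q$.
\end{cor}

\subsection{Triples of pairs}
A \textbf{pair} $u$ consists of two standard primes, labeled $(u,0)$ and $(u,1)$. We write
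$$\alpha_u=c_{u,0}+c_{u,1},\qquad\psi_u=\varepsilon\circ\alpha_u.$$
Two disjoint pairs $u,v$ are \textbf{unlinked} if $\alpha_u(\phi_{v,i})=\alpha_v(\phi_{u,i})=0$ for $i=0,1$. Then $\alpha_u$ vanishes on all decomposition groups above the primes of $v$, and vice versa.

Let $v,w$ be unlinked. The class $\psi_w\cup\alpha_v\in\Br(F)[2]$ is everywhere locally trivial, because at each place either one factor is trivial or both are unramified. So there is a cochain $\Phi=\Phi_{w,v}:G_K\to R$ with
\begin{equation}\label{Phi}
\Phi(gh)=\Phi(g)+g\Phi(h)+\psi_w(g)\,g\alpha_v(h).
\end{equation}
Equivalently, $\alpha_v+t\Phi$ is a cocycle with values in $R[t]/(t^2)$, where $g$ acts as $g(1+\psi_w(g)t)$.

We normalize $\Phi$ by adding cocycles. Since $\mathcal O_{F,S}$ is principal, we can make it unramified outside $S$ and the four primes of $v$ and $w$. Adding right multiples of the $c_p$, we can then make $\Phi(\sigma_p)=0$ at those four primes too. For a third pair $u$, unlinked with both, define
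$$\rho_w(u,v)=\Phi_{w,v}(\phi_{u,0})+\Phi_{w,v}(\phi_{u,1})\in R.$$

\begin{lem}\label{redei}
Let $\mathcal U$ be a finite set of mutually unlinked pairs, and let $u'\ne v'$ be two of them. There is a finite Galois extension $\Omega/K$ with the following property. Suppose that $w$ is a pair unlinked with all of $\mathcal U$, and that $\phi_{w,1}$ agrees on $\Omega$ with $\phi_{w,0}[\sigma_{u',0},\sigma_{v',0}]$. Then for distinct $u,v\in\mathcal U$ we have
$$\rho_w(u,v)=\begin{cases}1&\text{if }\{u,v\}=\{u',v'\},\\0&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{proof}
Fix $u\ne v$ and $\beta\in\Gamma$, and work on $G_F$. Let $a$ be the coefficient of $1$ in $\alpha_u$, and let $b$ be the coefficient of $\beta$ in $\alpha_v$. As above, there is a cochain $\Theta:G_F\to\F_2$ with $d\Theta=b\cup a$ that is unramified outside $S$ and the primes of $F$ where $a$ or $b$ ramifies. Choose $\Omega\supset F$ so that $a$, $b$ and $\Theta$ factor through $\Gal(\Omega/F)$ for all $u,v,\beta$.

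Let $\Phi_\beta$ be the coefficient of $\beta$ in $\Phi_{w,v}$. Then $d\Phi_\beta=\psi_w\cup b$, so
$$\Phi_\beta\cup a+\psi_w\cup\Theta$$
is a $2$-cocycle on $G_F$. We compute its local invariants.
\begin{itemize}
\item Above $S$ and above $v$, both $a$ and $\psi_w$ vanish, and the invariant is $0$.
\item At the two primes outside $S$ where $a$ ramifies, $\psi_w$ vanishes and $\Phi_\beta$ is an unramified character. The invariants are $\Phi_\beta(\phi_{u,0})$ and $\Phi_\beta(\phi_{u,1})$.
\item At a prime above $w$, both $a$ and $b$ vanish, $\psi_w$ is ramified, and $\Theta$ is an unramified character. The invariant is the value of $\Theta$ at Frobenius.
\item At all other primes everything is unramified, and the invariant is $0$.
\end{itemize}
The invariants sum to zero. Writing ${}^\gamma g$ for conjugation by a fixed lift of $\gamma$, we find that the coefficient of $\beta$ in $\rho_w(u,v)$ is
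$$\sum_{\gamma\in\Gamma}\bigl(\Theta({}^\gamma\phi_{w,0})+\Theta({}^\gamma\phi_{w,1})\bigr)=\sum_{\gamma\in\Gamma}\Theta\bigl([{}^\gamma\sigma_{u',0},{}^\gamma\sigma_{v',0}]\bigr).$$
Now $\Theta([g,h])=a(g)b(h)+a(h)b(g)$. For $y\in\mathcal U$, we have $a({}^\gamma\sigma_{y,0})=\delta_{yu}\delta_{\gamma1}$ and $b({}^\gamma\sigma_{y,0})=\delta_{yv}\delta_{\gamma\beta}$. So the sum is $1$ exactly when $\beta=1$ and $\{u,v\}=\{u',v'\}$.
\end{proof}

\section{The Matrix Modulo 2}\label{modtwo}

\subsection{Admissible matrices}
By Corollary \ref{choose}, we can enlarge a set $Z$ of marked primes by standard primes so as to realize any matrix of the shape
\begin{equation}\label{shape}
\overline{\mA}=\begin{pmatrix}X_Z&Y\\Y^*&W\end{pmatrix},
\end{equation}
where $Y$ and $W$ have entries in $R$, and $W$ is Hermitian with all diagonal entries equal to $s$. The main result of this section is that such matrices are enough for our purposes.

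\begin{prop}\label{inverse}
Let $\Hb$ be a Hermitian matrix over $\Lb$ with zero diagonal, indexed by a finite set $I$. There is a matrix \eqref{shape}, with $W$ indexed by a set $O\supset I$, that is invertible over $\Lb$ and whose inverse has $I\times I$ block $\Hb$.
\end{prop}

Call a matrix \textbf{even} if it has the form $G+G^*$. Equivalently, it is Hermitian and its diagonal entries have the form $b+b^*$. We first show how to obtain the operators $\xi(g)$.

\begin{lem}\label{special}
Given $g_1,\dots,g_m\in G_F$, there are a set $Z$ of marked primes, a matrix $U$ over $R$ and an even matrix $W_0$ over $R$ such that
$$U^*X_ZU=W_0+\bigoplus_{i=1}^m\begin{pmatrix}0&\xi(g_i)\\\xi(g_i)^*&0\end{pmatrix}.$$
\end{lem}

\begin{proof}
Fix $i$. There are infinitely many disjoint triples $(p_1,p_2,p_3)$ of marked primes whose Frobenius elements agree with $g_i$ on $F_1$. For each triple, the vectors $a=e_{p_1}+e_{p_2}$ and $b=e_{p_1}+e_{p_3}$ are balanced. Choose three triples with the same value of $(a^*La,\,b^*Lb)\in R^2$. With subscripts indicating the triple, put
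$$y_i=a_1+a_2,\qquad y_i'=b_1+b_3.$$
Use disjoint sets of primes for different $i$, let $Z$ consist of all these primes, and let $U$ have columns $y_1,y_1',\dots,y_m,y_m'$.

By Lemma \ref{quadrec}, $U^*X_ZU$ is Hermitian, and $y^*Ly'=(y'^*Ly)^*$ for balanced vectors with disjoint supports. Hence $y_i^*Ly_i$ and $y_i'^*Ly_i'$ are even. The supports of $y_i$ and $y_i'$ have four elements each and meet in one prime. So the diagonal matrix $\diag(\xi(\phi_p))$ contributes only the term $\xi(g_i)$ to $y_i^*X_Zy_i'$ and to $y_i'^*X_Zy_i$. Taking the entries of $W_0$ on and above the diagonal from $U^*L_ZU$ gives the result.
\end{proof}

\subsection{Schur complements}
In characteristic $2$, the Schur complement of an invertible block $d$ in $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is $a+bd^{-1}c$. This operation is transitive. If the Schur complement is invertible, then so is the whole matrix, and the corresponding block of its inverse is the inverse of the Schur complement.

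\begin{proof}[Proof of Proposition \ref{inverse}]
The even matrix $H_1=\left(\begin{smallmatrix}0&1\\1&\Hb\end{smallmatrix}\right)$ has inverse $\left(\begin{smallmatrix}\Hb&1\\1&0\end{smallmatrix}\right)$. So it is enough to obtain $H_1$ from a matrix \eqref{shape} by successive Schur complements, keeping only indices of $W$.

\smallskip\noindent\emph{Step 1.} We use Higman's linearization trick. Write $H_1=G+G^*$. Every entry of $G$ is a sum of products of elements of $\Gamma$ and operators $\xi(g)$. A product $\lambda_1\cdots\lambda_r$ is the corner entry of the inverse of the unipotent matrix with superdiagonal $\lambda_1,\dots,\lambda_r$. Taking a direct sum of such matrices, we get $G=bP^{-1}a$. Here $a$ and $b$ have entries $0$ and $1$, and $P$ is unipotent, with each entry either in $R$ or equal to some $\xi(g)$. Then $H_1$ is a Schur complement of
$$H_2=\begin{pmatrix}0&a^*&b\\a&0&P\\b^*&P^*&0\end{pmatrix}.$$

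\smallskip\noindent\emph{Step 2.} Apply Lemma \ref{special} to the list of entries $\xi(g)$ of $P$, and multiply $U$ on the right by a matrix of zeros and ones that puts them in the correct positions. This gives $H_2=W_1+U^*X_ZU$ with $W_1$ even over $R$. Since $\left(\begin{smallmatrix}X_Z&1\\1&0\end{smallmatrix}\right)$ has inverse $\left(\begin{smallmatrix}0&1\\1&X_Z\end{smallmatrix}\right)$, the matrix $H_2$ is a Schur complement of
$$H_3=\begin{pmatrix}X_Z&1&0\\1&0&U\\0&U^*&W_1\end{pmatrix}.$$

\smallskip\noindent\emph{Step 3.} The matrix $H_3$ has the shape \eqref{shape}, except that its diagonal entries outside $Z$ have the form $b+b^*$ with $b\in R$. Put $J=\left(\begin{smallmatrix}s&s+1\\s+1&s\end{smallmatrix}\right)$ and $y=(1+b,\ b)$. Then $J^2=1$ and $yJy^*=s+b+b^*$, so $b+b^*$ is the Schur complement of $J$ in $\left(\begin{smallmatrix}s&y\\y^*&J\end{smallmatrix}\right)$. Adding two indices in this way for each diagonal entry outside $Z$ completes the proof.
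\end{proof}

\section{A Family of Twists}\label{family}

Fix a matrix $H$ as in Theorem \ref{prescribe}, indexed by a set $Q$, and an integer $N\geq1$. In this section we construct characters $\chi_x$ and $Q\times Q$ matrices $f(x)$ over $\Lambda$, and we show that $f(x)$ governs the Selmer group. All bounds are independent of $H$, $N$ and $x$.

\subsection{Choosing the primes}
A \textbf{type} is a tuple $(j,q,q',\lambda)$ with $1\le j\le k-1$, with $q\ne q'$ in $Q$, and with $\lambda\in\Lb$. For each type we take $N$ \textbf{chains}, each consisting of $3j$ new symbols
$$u_1,v_1,w_1,\ \dots,\ u_j,v_j,w_j.$$
Call the $u_l$ and $v_l$ \textbf{links} and the $w_l$ \textbf{switches}. Let $V$ be the set of all these symbols.

Extend the reduction of $H$ to a Hermitian matrix $\Hb$ on $Q\sqcup V$ by setting, for each chain,
\begin{equation}\label{Hbar}
\Hb_{q,u_1}=\lambda,\qquad \Hb_{v_l,u_{l+1}}=1\quad(l<j),\qquad\Hb_{v_j,q'}=1.
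\end{equation}
All new entries not forced by symmetry are zero. Let $\overline{\mA}$ be given by Proposition \ref{inverse}, and let $\mL=\left(\begin{smallmatrix}L_Z&Y\\Y^*&W\end{smallmatrix}\right)$, a matrix over $R$. We call the elements of $Z\sqcup O$ \textbf{slots}.

Each slot in $Z$ is already a marked prime. We attach a pair to each slot in $V$, and a single standard prime to each other slot in $O$, subject to two conditions.
\begin{enumerate}
\item[(P1)] The new primes have $L_{pp}=s$. If $p,p'$ are attached to distinct slots $u,v$, then $L_{pp'}=\mL_{uv}$.
\item[(P2)] If $w=w_l$ is a switch and $u,v$ are distinct links, then $\rho_w(u,v)$ is $1$ when $\{u,v\}=\{u_l,v_l\}$ and is $0$ otherwise.
\end{enumerate}
Note that (P1) makes all the pairs mutually unlinked.

To achieve this, choose the primes one at a time, with the switches last. Corollary \ref{choose} and Lemma \ref{quadrec} give (P1). For the second prime of a switch $w_l$, apply instead Lemma \ref{spin} to $g=\phi_{w_l,0}[\sigma_{u_l,0},\sigma_{v_l,0}]$. Take $\Omega$ large enough for Lemma \ref{redei} and for all the cocycles $c_p$ chosen so far. These cocycles kill the commutator, so (P1) still holds, and Lemma \ref{redei} gives (P2).

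Let $P$ be the set of all these primes. Choose one more standard prime $p_0$ such that
$$\psi_{p_0}(\phi_p)=\sum_{v\notin Q}\varepsilon(\mL_{uv})\qquad\text{whenever $p$ is attached to the slot $u$.}$$
There are infinitely many choices, by Corollary \ref{choose} and Lemma \ref{quadrec}.

A point $x\in\{0,1\}^V$ selects one prime $p_u(x)$ in each slot $u$, namely $(u,x_u)$ if $u\in V$. Define
$$\chi_x=(-1)^{\psi_{p_0}+\sum_{v\notin Q}\psi_{p_v(x)}}.$$
The primes of $P$ that ramify in $\chi_x$ are the $p_v(x)$ with $v\notin Q$. The choice of $p_0$ gives $\chi_x(\phi_{p_u(x)})=1$ for every slot $u$. Regarding the $\psi_v$ as taking the values $0,1\in\Z$, we have
\begin{equation}\label{chix}
\chi_x=\chi_0\prod_{v\in V}(1-2x_v\psi_v).
\end{equation}

\subsection{A presentation}
Put $\Sigma=S\cup\{p_0\}$. Let $\cG$ be the Galois group over $K$ of the maximal pro-$2$ extension of $F$ unramified outside $\Sigma\cup P$, and let $\cG_F$ be its subgroup fixing $F$.

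The analogous group with ramification only in $S$ is finitely generated. Fix $z_1,\dots,z_m\in G_K$ generating it, where $m$ is bounded, and put $z_0=\sigma_{p_0}$. By the Burnside basis theorem for $\cG_F$, the $z_i$ and the $\sigma_p$ with $p\in P$ generate $\cG$.

Let $\cF$ be the free profinite group on corresponding symbols $\tilde z_i,\tilde\sigma_p$, and let $\cN=\ker(\cF\to\cG)$. Choose lifts $\tilde\phi_p\in\cF$ of the $\phi_p$. Then $\cN$ contains the tame relations
$$r_p=\tilde\phi_p\tilde\sigma_p\tilde\phi_p^{-1}\tilde\sigma_p^{-Np}\qquad(p\in P).$$

\begin{lem}\label{defect}
Let $M'$ be a $\cG$-module of bounded $2$-power order. Among the cocycles $\cF\to M'$ that vanish on every $r_p$, those that factor through $\cG$ form a subgroup of bounded index.
\end{lem}

\begin{proof}
Let $h(M')$ be the group of $\cF$-equivariant homomorphisms $\cN\to M'$ that kill every $r_p$. Restriction to $\cN$ embeds the quotient in question into $h(M')$. The functor $h$ is left exact. Since $\cG_F$ is pro-$2$, each composition factor of $M'$ is a simple $R$-module and so embeds in $R$. It therefore suffices to bound $h(R)$.

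Consider the exact sequence
$$H^1(\cG,R)\to H^1(\cF,R)\to\Hom_{\cF}(\cN,R)\to H^2(\cG,R).$$
The cocycles $\sum c_py_p$ take arbitrary values on the $\sigma_p$, so the cokernel of the first map has order at most $(\#R)^{m+1}$.

An element of $h(R)$ defines an extension of $\cG$ by $R$ in which the images of $\tilde\sigma_p$ and $\tilde\phi_p$ satisfy the tame relation. This relation presents the maximal pro-$2$ quotient of $D_p$. Hence the image of the extension class in $\Br(F)[2]$ is trivial above $P$. It is also trivial outside $\Sigma\cup P$, where it is unramified. So it lies in a group of bounded order.

Finally, the map $H^2(\cG,R)=H^2(\cG_F,\F_2)\to\Br(F)[2]$ is injective. Indeed, suppose $G_F\to\cG_F$ lifts to a central extension by $\F_2$. Since $\mathcal O_{F,S}$ is principal, a quadratic twist of the lift is unramified outside $\Sigma\cup P$. This twist factors through $\cG_F$ and splits the extension.
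\end{proof}

\subsection{The matrix \texorpdfstring{$f(x)$}{f(x)}}
Every function on $\{0,1\}^V$ with values in an abelian group is uniquely a multilinear polynomial $\sum_{J\subset V}\lambda_Jx^J$. Let $\cR$ be the ring of $\Lambda$-valued functions with $\lambda_J\in2^{|J|}\Lambda$ for all $J$. By \eqref{chix}, we can let $g\in\cF$ act on $\cR$ by left multiplication by $\chi_x(g)g$.

A cocycle on $\cF$ can be prescribed freely on the generators. For $p\in P$, define a cocycle $\bc_p:\cF\to\cR$ by taking $\bc_p(\tilde\sigma_{p'})=\delta_{pp'}$ and taking $\bc_p(\tilde z_i)$ to be a lift to $\Lambda$ of $c_p(z_i)$. If $p=(v,1)$ for a link $v$, we add to $\bc_p(\tilde z_i)$ the term $\sum_w2x_w\Phi_{w,v}(z_i)$. Here $w$ runs over the switches, and the values of $\Phi_{w,v}$ are lifted to $\Lambda$.

Define a matrix indexed by the slots:
$$\mA(x)_{uv}=\bc_{p_v(x)}\bigl(\tilde\phi_{p_u(x)}\bigr)(x)+\delta_{uv}\,\xi(\phi_{p_u(x)}).$$
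We have $\bc_p\equiv c_p\pmod2$, since both sides are cocycles and they agree on generators. So (P1) gives $\mA(x)\equiv\overline{\mA}\pmod 2$ for every $x$. Thus $\mA(x)$ is invertible, and we let
$$f(x)=\text{the $Q\times Q$ block of }\mA(x)^{-1}.$$
By construction, $f(x)\equiv H\pmod2$.

Call a $Q\times Q$ matrix \textbf{blocked} if $Q$ has a partition into a bounded number of classes such that the $(q,q')$ entry depends only on the classes of $q$ and $q'$.

\begin{prop}\label{selmer}
Let $x\in\{0,1\}^V$.

a) For each direct factor $B$ of $A$, the group $\Sel_{2^k}(B^{\chi_x}/K)$ is close to the kernel of $f(x)$ on $B[2^k]^Q$.

b) The matrix $f(x)-f(x)^*$ is blocked.
\end{prop}

\begin{proof}
Write $\chi=\chi_x$ and $M'=B^\chi[2^k]$. At a prime outside $S$ that is unramified in $\chi$, the Selmer condition is that the class be unramified. So Selmer classes are represented by cocycles $c$ on $\cG$, and at such a prime $p\in P$ the condition reads
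\begin{equation}\label{unr}
c(\sigma_p)=0.
\end{equation}

Now let $p\in P$ ramify in $\chi$. Then $\sigma_p$ acts as $-1$ on $B^\chi[2^\infty]$, so $B^\chi(K_p)/2^k$ is generated by the $2$-torsion. The Kummer cocycles are therefore given by $c(\sigma_p)=-2t$ and $c(\phi_p)=(\phi_p-1)t$, with $t\in B[2^{k+1}]$. Thus the Selmer condition is
\begin{equation}\label{ram}
c(\phi_p)+\xi(\phi_p)c(\sigma_p)=0.
\end{equation}

A cocycle on $\cF$ that satisfies the appropriate one of these two conditions at $p$ kills $r_p$. This is clear for \eqref{unr}. For \eqref{ram} we have
$$c(\tilde\phi_p\tilde\sigma_p\tilde\phi_p^{-1})=2c(\tilde\phi_p)+\phi_pc(\tilde\sigma_p)=c(\tilde\sigma_p)=c(\tilde\sigma_p^{Np}).$$

Let $\mathcal C$ be the group of cocycles $\cF\to M'$ that satisfy these conditions at all $p\in P$. The coboundaries and the groups $H^1(K_v,M')$ for $v\in\Sigma$ have bounded order. Together with Lemma \ref{defect}, this shows that $\mathcal C$ is close to the Selmer group.

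For a vector $a$ with entries in $M'$, indexed by the slots, define the cocycle
$$c_a(g)=\sum_v\bc_{p_v(x)}(g)(x)\,a_v.$$
It satisfies $c_a(\tilde\sigma_{p_v(x)})=a_v$, and it vanishes on the other $\tilde\sigma_p$. It lies in $\mathcal C$ if and only if $a$ vanishes on $Q$ and $\mA(x)a$ vanishes off $Q$. Such cocycles have index at most $(\#M')^{m+1}$ in $\mathcal C$, because they are singled out by their values on the $\tilde z_i$. The map $a\mapsto\mA(x)a$ identifies them with the kernel of $f(x)$. This proves a).

For b), take $B=A$. Given $b\in M^Q$, extend it by zero to all slots, and put $a=\mA(x)^{-1}b$ and $c=c_a$. Then $c$ satisfies the Selmer conditions at the primes of $P$ not attached to $Q$. At the prime attached to $q\in Q$ we have
$$c(\tilde\phi_q)=b_q,\qquad c(\tilde\sigma_q)=(f(x)b)_q.$$
Here $D_q$ acts trivially on $M'$ and $Nq\equiv1\pmod{2^k}$, so $c$ kills $r_q$ as well. By Lemma \ref{defect}, there is a subgroup $U\subset M^Q$ of bounded index such that, for $b\in U$, the cocycle $c$ factors through $\cG$ and is locally trivial at $\Sigma$.

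Take $b,b'\in U$, with cocycles $c,c'$. Local Kummer images are isotropic for the Tate pairing \cite[\S I.3]{Milne}, so $c\cup c'$ has trivial invariants outside $Q$. For $q\in Q$, the cup product on $H^1(K_q,\Z/2^k)$ is alternating, since $\mu_{2^{k+1}}\subset K_q$. Write the Weil pairing additively by means of $\zeta$. Our normalization of $\sigma_q$ shows that the invariant at $q$ is, up to a sign independent of $q$,
$$\langle c(\sigma_q),c'(\phi_q)\rangle-\langle c(\phi_q),c'(\sigma_q)\rangle.$$
Summing over $q$ gives $\langle(f(x)-f(x)^*)b,b'\rangle=0$.

It follows that the image of $f(x)-f(x)^*$ has order at most $[M^Q:U]^2$. Each column of this matrix is a homomorphism from $M$ to that image, so the number of distinct columns is bounded. The matrix is skew-Hermitian, so the same holds for its rows. Hence it is blocked.
\end{proof}

\section{Equidistribution}\label{equi}

Let $\cM$ be the additive group of $Q\times Q$ matrices over $\Lambda$. For a type $\tau=(j,q,q',\lambda)$, let $\Delta_\tau\in\cM/2^{j+1}\cM$ have entry $2^j\lambda$ at $(q,q')$, entry $2^j\lambda^*$ at $(q',q)$, and zeros elsewhere. Let $\cW_j$ be the subgroup generated by the $\Delta_\tau$ for fixed $j$. It contains the class of every Hermitian matrix in $2^j\cM$ with zero diagonal.

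We show that, for uniformly random $x$, the distribution of $f(x)$ modulo $2^{j+1}$ is almost invariant under $\cW_j$.

\subsection{The terms of top degree}
Fix a constant lift $\mA_0$ of $\overline{\mA}$, and put $D(x)=\mA_0-\mA(x)$.

\begin{lem}\label{entries}
a) The coefficient of $x^J$ in $D_{uv}$ lies in $2^e\Lambda$, where $e=\max(1,|J\smallsetminus\{u,v\}|)$.

b) If $u,v$ are distinct links and $w$ is a switch, then the coefficient of $x_ux_vx_w$ in $D_{uv}$ is congruent to $2\rho_w(u,v)$ modulo $4\Lambda$.
\end{lem}

\begin{proof}
The function $\mA_{uv}$ is a sum of elements of $\cR$ multiplied by indicator functions of the values of $x_u$ and $x_v$. (There is no such factor for a slot outside $V$.) Also $D\equiv0\pmod2$. This gives a).

For b), let $C_0$ and $C_w$ be the constant term and the coefficient of $x_w$ in the cocycle $\bc_{v,0}+\bc_{v,1}$. Modulo $4\Lambda$, an element of $\cR$ has degree at most $1$. So the coefficient we want is congruent to $C_w(\tilde\phi_{u,0})+C_w(\tilde\phi_{u,1})$.

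We know that $C_0\equiv\alpha_v\pmod2$ and that $C_w$ takes values in $2\Lambda$. The cocycle identity and \eqref{chix} then give
$$C_w(gh)\equiv C_w(g)+gC_w(h)+2\psi_w(g)\,g\alpha_v(h)\pmod{4\Lambda}.$$
By \eqref{Phi}, the function $2\Phi_{w,v}$ satisfies the same identity. The two functions agree on the generators of $\cF$, by the definition of the $\bc_p$ and the normalization of $\Phi_{w,v}$. Hence $C_w\equiv2\Phi_{w,v}\pmod{4\Lambda}$, which gives b).
\end{proof}

For a type $\tau$ with first entry $j$, sort the symbols in its $N$ chains into sets $V_1,\dots,V_{3j}$ according to their position in the chain. A \textbf{transversal} is a set containing exactly one element of each $V_i$ and nothing else.

\begin{lem}\label{top}
Modulo $2^{j+1}$, the polynomial $f$ has degree at most $3j$. If $J$ is a transversal for $\tau$, then the coefficient of $x^J$ in $f$ is congruent to $\Delta_\tau$ when $J$ is a chain, and to $0$ otherwise.
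\end{lem}

\begin{proof}
Expand the finite series
$$\mA^{-1}=\sum_{r\ge0}(\mA_0^{-1}D)^r\mA_0^{-1}.$$
A contribution to the coefficient of $x^J$ chooses $r$ entries $D_{a_lb_l}$ and a monomial $x^{J_l}$ in each, with $J=\bigcup J_l$. By Lemma \ref{entries}, it is divisible by $2^{\sum e_l}$, where $e_l\geq1$ and $|J_l|\le e_l+2\le3e_l$. So it vanishes modulo $2^{j+1}$ if $|J|>3j$.

If $|J|=3j$, the contribution vanishes unless equality holds throughout. In that case $r=j$, and the $J_l$ are disjoint triples $\{a_l,b_l,y_l\}\subset V$.

Let $J$ be a transversal. The entries of $\mA_0^{-1}$ that occur in such a contribution to $f$ have both indices in $Q\sqcup V$, so they reduce to entries of $\Hb$. The rows and columns of $\Hb$ indexed by switches are zero, so the $a_l$ and $b_l$ must be links. Since $J$ contains $j$ switches, these are the $y_l$. By Lemma \ref{entries}, the contribution to the $(q_1,q_2)$ entry of $f$ is
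$$2^j\,\Hb_{q_1a_1}\,\rho_{y_1}(a_1,b_1)\,\Hb_{b_1a_2}\cdots\rho_{y_j}(a_j,b_j)\,\Hb_{b_jq_2}.$$
By \eqref{Hbar} and (P2), this vanishes unless the triples run along a single chain, from one end to the other. The two directions give the two entries of $\Delta_\tau$.
\end{proof}

\begin{prop}\label{invariant}
Let $1\le j\le k-1$, and put $\eta_N=(1-2^{1-3j})^{N/2^{3j}}$. For every $y\in\cM/2^{j+1}\cM$ and every $\Delta\in\cW_j$, the probabilities that $f(x)\equiv y$ and that $f(x)\equiv y+\Delta$ differ by at most $2\eta_N$.
\end{prop}

\begin{proof}
By Fourier inversion, it suffices to prove that $|\mathbf E\,\theta(f(x))|\le\eta_N$ for every character $\theta$ of $\cM/2^{j+1}\cM$ that is nontrivial on $\cW_j$. Choose $\tau$ with $\theta(\Delta_\tau)=-1$, put $d=3j$, and fix the variables outside $V_1\cup\dots\cup V_d$.

Let $x,x'$ be independent uniform choices of the remaining variables. For $\epsilon\in\{0,1\}^d$, let $x^\epsilon$ agree on $V_i$ with $x$ if $\epsilon_i=0$ and with $x'$ if $\epsilon_i=1$. Applying the Cauchy--Schwarz inequality once for each $V_i$ gives the box inequality
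$$\bigl|\mathbf E\,\theta(f(x))\bigr|^{2^d}\le\mathbf E\,\theta\Bigl(\sum_\epsilon(-1)^{|\epsilon|}f(x^\epsilon)\Bigr).$$
The alternating sum kills every monomial that misses some $V_i$. By Lemma \ref{top}, it is congruent to
$$\Delta_\tau\sum_{J}\ \prod_{v\in J}(x_v-x'_v),$$
where $J$ runs over the $N$ chains of type $\tau$. The $N$ products are independent, and each is odd with probability $2^{-d}$. So the right side of the box inequality equals $(1-2^{1-d})^N$. Averaging over the fixed variables finishes the proof.
\end{proof}

\subsection{Reaching the target}
Proposition \ref{invariant} gives no control over the diagonal of $f(x)$ or over $f(x)-f(x)^*$. We absorb both into a blocked error, one binary digit at a time.

\begin{proof}[Proof of Theorem \ref{prescribe}]
We prove the following claim by induction on $j$, for $0\le j\le k-1$. There is a $\delta_j>0$, independent of $N$, such that for all large $N$ there is a blocked matrix $\mE_j$ for which
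$$f(x)\equiv H+\mE_j\pmod{2^{j+1}}$$
with probability at least $\delta_j$. For $j=0$, take $\mE_0=0$ and $\delta_0=1$.

Let $j\geq1$. Some lift of the class of $H+\mE_{j-1}$ to $\cM/2^{j+1}\cM$ is attained with probability at least $\delta_{j-1}/\#\cM$. Pick an $x$ attaining it, and put
$$G=f(x)-H-\mE_{j-1}\in2^j\cM.$$
By Proposition \ref{selmer}, the matrix $G-G^*$ is blocked. Refine its partition so that $G_{qq}$ is constant on each class, which multiplies the number of classes by at most $\#\Lambda$. Order the classes, and define
$$G'_{qq'}=\begin{cases}G_{qq}&\text{if $q$ and $q'$ are in the same class,}\\0&\text{if the class of $q$ precedes that of $q'$,}\\(G-G^*)_{qq'}&\text{otherwise.}\end{cases}$$
Then $G'$ is blocked, lies in $2^j\cM$, has the same diagonal as $G$, and satisfies $G'-G'^*=G-G^*$. Thus $G'-G$ is Hermitian with zero diagonal, so its class lies in $\cW_j$.

Put $\mE_j=\mE_{j-1}+G'$. By Proposition \ref{invariant}, the class of $H+\mE_j$ is attained with probability at least $\delta_{j-1}/\#\cM-2\eta_N$. Since $\eta_N\to0$, the claim follows. The number of classes depends only on $A$, $K$ and $k$, since there are at most $k-1$ steps.

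As $2^k\Lambda=0$, we obtain an $x$ with $f(x)=H+\mE$ and $\mE$ blocked. The image of $\mE$ on $B[2^k]^Q$ has bounded order, so $\ker f(x)\cap\ker H$ has bounded index in both kernels. Proposition \ref{selmer} now shows that $\chi_x$ has the required property. This character is ramified at $p_0$, for which there were infinitely many choices.
\end{proof}

\section{Near-companions and Tate--Shafarevich Groups}\label{apps}

\subsection{Elliptic curves}
Take $A=E_1\times E_2$ with the product polarization. Each $M_i=E_i[2^k]$ is a $\Lambda$-module, on which $*$ is the adjoint for a perfect pairing.

\begin{proof}[Proof of Theorem \ref{main}]
It is clear that (i) implies (ii).

That (iii) implies (i) is the result of Mazur and Rubin, and we recall the argument. At a prime outside $S$ that is unramified in $\chi$, the local condition for $E_i^\chi$ is the unramified one. At a ramified prime outside $S$, it is the Kummer image of the rational $2$-torsion, which is determined by $E_i^\chi[2^{k+1}]$. So both Selmer groups have bounded index in the single group defined by the conditions outside $S$.

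Now assume (ii). Let $G$ be an $a\times b$ matrix over $\Lambda$, and let $h_i(G)$ be the order of the kernel of $G:M_i^b\to M_i^a$. By duality, the kernel of $G^*$ has the same order as the cokernel of $G$, namely $h_i(G)4^{k(a-b)}$. So the kernel of
$$\begin{pmatrix}0&G\\G^*&0\end{pmatrix}$$
on $M_i^{a+b}$ has order $h_i(G)^24^{k(a-b)}$.

Apply Theorem \ref{prescribe} to the direct sum of $r$ copies of this matrix. By (ii), the quantity $(h_1(G)/h_2(G))^{2r}$ and its inverse are bounded independently of $r$. Hence $h_1(G)=h_2(G)$. Every finite left $\Lambda$-module $Y$ is presented by some $G$, so
$$\#\Hom_\Lambda(Y,M_1)=\#\Hom_\Lambda(Y,M_2)\qquad\text{for all finite }Y.$$

We now use the counting argument of Lov\'asz \cite{Lovasz}. Sorting homomorphisms by their kernels and inducting on $\#Y$, we see that every $Y$ has equally many embeddings into $M_1$ and into $M_2$. Taking $Y=M_1$ gives an isomorphism of $\Lambda$-modules $M_1\to M_2$.

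Lift it to a group isomorphism $\iota:T_2E_1/2^{k+1}\to T_2E_2/2^{k+1}$. Then $g\mapsto g\iota g^{-1}-\iota$ is a cocycle with values in $\Hom(E_1[2],E_2[2])$. It vanishes on $G_F$, because for $g\in G_F$ we have
$$g\iota-\iota g=2\bigl(\xi(g)\iota-\iota\xi(g)\bigr)\equiv0\pmod{2^{k+1}}.$$

Since $E_1[2]\cong E_2[2]$, the group $\Gamma$ acts faithfully on $E_2[2]$. A Sylow $2$-subgroup of $\Gamma$ therefore has order at most $2$, and $E_2[2]$ is a free module over its group algebra. So $\Hom(E_1[2],E_2[2])$ is a projective $R$-module, and its first cohomology group vanishes. We can thus change $\iota$ by a multiple of $2^k$ to make it $G_K$-equivariant. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{isog}]
An isogeny of odd degree gives (iii) for all $k$. Conversely, if (iii) holds for all $k$, then $T_2E_1\cong T_2E_2$ by compactness. Faltings' theorem \cite{Faltings} states that
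$$\Hom_K(E_1,E_2)\otimes\Z_2=\Hom_{G_K}(T_2E_1,T_2E_2).$$
So some $K$-isogeny agrees with this isomorphism modulo $2$, and that isogeny has odd degree.
\end{proof}

\subsection{Abelian varieties}

\begin{proof}[Proof of Corollary \ref{sha}]
By Zarhin's trick \cite{Zarhin}, the variety $A=(B\times B^\vee)^4$ has a principal polarization over $K$. Apply Theorem \ref{prescribe} at level $2^{k+1}$ to the direct sum of $t$ copies of $\left(\begin{smallmatrix}0&2^k\\2^k&0\end{smallmatrix}\right)$. We obtain infinitely many $\chi$ for which $\Sel_{2^{k+1}}(B^\chi/K)$ is close to $B[2^k]^{2t}$, with a constant independent of $t$.

In particular $2^k\Sel_{2^{k+1}}(B^\chi/K)$ has bounded order. This bounds the rank of $B^\chi(K)$, and hence the order of $B^\chi(K)/2^{k+1}$. So $G=\Sha(B^\chi/K)[2^{k+1}]$ is also close to $B[2^k]^{2t}$.

The number of cyclic factors of $G$ of order exactly $2^k$ is
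$$\log_2\#(2^{k-1}G)-2\log_2\#(2^kG)=4t\dim B+O(1).$$
The $2$-primary part of $\Sha(B^\chi/K)$ is cofinitely generated, so it has the same number of cyclic summands of order $2^k$. Taking $t$ large completes the proof.
\end{proof}

\end{document}
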